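\documentclass[leqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example*}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}

\title[Positively curved shrinking Ricci solitons]{Non-trivial shrinking Ricci solitons with positive sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that positive sectional curvature does not force a complete gradient shrinking Ricci soliton to be Einstein. For every large $n$ we construct non-trivial, positively curved shrinking solitons on $\C P^n$ and on $\HH P^n$, and their number grows linearly with $n$. On $\C P^n$ the curvature can be confined to $[1-C/n,4+C/n]$. Hence $1/4$ is the optimal dimension-free pinching constant for triviality. The examples are perturbations of Hopf quotients of ellipsoids.
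\end{abstract}

\maketitle

\section*{Introduction}

A gradient shrinking Ricci soliton is a complete Riemannian manifold $(M^m,g)$ together with a smooth function $f$, the potential, such that
\begin{equation}\label{soliton}
Ric+\Hess(f)=\lambda g
\end{equation}
for a constant $\lambda>0$. The soliton is trivial if $f$ is constant, so that $g$ is Einstein. Tracing (\ref{soliton}) gives $S+\Delta f=m\lambda$, where $S$ is the scalar curvature. Thus a compact soliton is trivial as soon as $S$ is constant. There are two classical sources of examples.

\begin{example*}
The product of a compact Einstein manifold of Ricci curvature $\lambda$ with $\R^l$ is a shrinking soliton, with potential $\frac{\lambda}{2}|y|^2$, $y\in\R^l$. These products and their finite quotients are called rigid, \cite{PW}.
\end{example*}

\begin{example*}
Many Fano manifolds carry non-trivial K\"ahler solitons, \cite{Ko}, \cite{C1}, \cite{WZ}. None of them has positive sectional curvature. Indeed, a compact, positively curved K\"ahler manifold is biholomorphic to $\C P^n$, \cite{Mo}, \cite{SY}, and every K\"ahler soliton on $\C P^n$ is a Fubini--Study metric, \cite{TZ}.
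\end{example*}

A central problem is to decide which curvature conditions make a soliton trivial or rigid. Pigola, Rimoldi and Setti \cite{PRS} studied it by means of the weighted Laplacian $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$. Among other things, they proved that a shrinking soliton has $S>0$ unless it is flat, and that $\inf S\le m\lambda$, with equality only in the trivial case.

Stronger positivity assumptions are known to give triviality. Compact shrinking solitons of dimension two or three are trivial, \cite{H}, \cite{I}. In any dimension, so are those with positive curvature operator, by B\"ohm and Wilking \cite{BW}, and those with positive, weakly $1/4$-pinched sectional curvature, by Brendle and Schoen \cite{BS1}, \cite{BS2}. As for non-compact solitons, Munteanu and Wang \cite{MW} showed that a shrinking soliton with non-negative sectional curvature and positive Ricci curvature is compact; see \cite{XZ} for recent work under the Ricci condition alone. These results lead to the question whether every shrinking soliton with positive sectional curvature is trivial, and whether every one with non-negative sectional curvature is rigid. We refer to \cite{C2} and \cite{ELM} for this circle of problems.

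Our first result answers both questions in the negative. To our knowledge, no counterexample was available in any dimension.

\begin{theorem}\label{th_main}
There are constants $n_0$ and $C$ such that, for every $n\ge n_0$, the manifold $\C P^n$ carries a non-trivial gradient shrinking Ricci soliton whose sectional curvature satisfies
\[
0<1-\frac{C}{n}\le \mathrm{Sec}\le 4+\frac{C}{n}.
\]
\end{theorem}

\begin{corollary}\label{cor_sharp}
{\rm (a)} Let $0<\delta\le1$. The statement ``every gradient shrinking Ricci soliton with $\delta\le\mathrm{Sec}\le1$ is trivial'' holds in all dimensions if and only if $\delta\ge1/4$.

{\rm (b)} In every sufficiently large dimension there is a complete, non-compact, gradient shrinking Ricci soliton with $\mathrm{Sec}\ge0$ which is not rigid.
\end{corollary}

Theorem \ref{th_main} should be compared with the work of Kr\"oncke \cite{Kr} and of Li and Zhang \cite{LZ}. They proved that the Fubini--Study metric is isolated among shrinking solitons, although it has infinitesimal deformations; see \cite{FL} for the passage from isolated compact solitons to their products with $\R^l$. The obstruction to integrating a deformation appears in general at second order, and at third order in certain exceptional directions. Our solitons arise from the competition between these two obstructions in directions close to the exceptional ones. They belong to a larger family, modelled on the following metrics.

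\begin{example*}
Let $\K$ be $\C$ or $\HH$, set $k=\dim_\R\K$ and $d=k-1$, and write $N=n+1=p_1+p_2$. For $\kappa>0$, the unit scalars act freely and isometrically on the ellipsoid
\[
\left\{(Z_1,Z_2)\in\K^{p_1}\oplus\K^{p_2}:\ \kappa^{-1}|Z_1|^2+|Z_2|^2=1\right\}.
\]
The quotient is a metric $g_\kappa$ on $\K P^n$, which has positive sectional curvature by the equations of Gauss and O'Neill. For $\kappa=1$ it is the Fubini--Study metric, with $1\le\mathrm{Sec}\le4$.
\end{example*}

In high dimension every $g_\kappa$ is almost a soliton. It can be corrected to an exact one when $\kappa\ne1$ solves
\begin{equation}\label{balance}
p_2\,\kappa+\frac{p_1}{\kappa}=\frac{N}{\sqrt d}.
\end{equation}

\begin{theorem}\label{th_family}
For every $0<\eta<1/2$ there are constants $N_0$ and $C$ with the following property. Let $p_1,p_2\ge\eta N$ be integers with $N=p_1+p_2\ge N_0$, and assume that either
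\begin{itemize}
\item[(i)] $\K=\C$, $p_1\ne p_2$ and $\kappa=p_1/p_2$, or
\item[(ii)] $\K=\HH$, $12p_1p_2\le(1-\eta)N^2$ and $\kappa$ is one of the two roots of (\ref{balance}).
\end{itemize}
Then $\K P^{N-1}$ carries a non-trivial gradient shrinking Ricci soliton with positive sectional curvature, invariant under $U(p_1,\K)\times U(p_2,\K)$. After rescaling, the minimum and the maximum of its sectional curvature differ from those of $g_\kappa$ by at most $C/N$.
\end{theorem}

\begin{corollary}\label{cor_count}
As $n\to\infty$, the number of pairwise non-homothetic, non-trivial shrinking solitons with positive sectional curvature is at least $(\frac12-o(1))n$ on $\C P^n$ and at least $(1-\sqrt{2/3}-o(1))n$ on $\HH P^n$. None of them is K\"ahler.
\end{corollary}

The proof is perturbative, with $1/N$ as the small parameter. We do not compute $n_0$, and we obtain no information in low dimensions, in particular in dimension four. We use an eigenfunction of $\Delta_f$ as a coordinate on the orbit space. In suitable unknowns, the soliton equation then becomes a triangular system of singularly perturbed ordinary differential equations. We solve it with holomorphic functions on a disc, which makes regularity at the singular orbits automatic and gives estimates independent of the dimension. One scalar condition remains, and its limit is (\ref{balance}).

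Several ingredients come from elsewhere. Cohomogeneity one solitons with orbits of this kind were studied in \cite{DW} and, numerically, in \cite{DHW}. The relation between Ricci flows and approximate solitons in a large-parameter limit goes back to \cite[Section 6]{P} and \cite{CT}. Adjusting a parameter so as to obtain holomorphic solutions across a turning point is a familiar device in singular perturbation theory, \cite{CRSS}, and our basic estimate uses the boundary lemma of \cite{J}.

\section{Basic equations}

We regard $M=\K P^n$ as the quotient of the unit sphere of $\K^{p_1}\oplus\K^{p_2}$ by the unit scalars, acting on the right, and we assume $p_i\ge3$. The index $i$ always takes the values $1,2$. Set
\[
t=|z_1|^2-|z_2|^2\in[-1,1],\qquad s_1=1+t,\qquad s_2=1-t,\qquad m_i=k(p_i-1).
\]
A prime denotes $d/dt$, and $e_1=-1$, $e_2=1$ are the zeros of $s_1$, $s_2$. The round metric of the unit sphere of $\K^{p_i}$ is $\gamma_i+|\theta_i|^2$, where $\theta_i$ is the Hopf connection form and $\gamma_i$ is the pull-back of the Fubini--Study metric of $\K P^{p_i-1}$. The tensor $\gamma_0=|\theta_1-\theta_2|^2$ descends to $\{|t|<1\}\subset M$.

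We consider the metrics
\begin{equation}\label{metric}
g=\frac{G}{4}\,dt^2+\frac1H\,\gamma_0+a_1\gamma_1+a_2\gamma_2,
\end{equation}
where $a_1,a_2,u,v$ are functions of $t$ and
\begin{equation}\label{GH}
H=\frac1{a_1}+\frac1{a_2}+u,\qquad G=\frac{a_1}{s_1^2}+\frac{a_2}{s_2^2}+v,\qquad \Psi=\frac1G .
\end{equation}

\begin{lemma}\label{lem_metric}
Suppose that $a_i/s_i$, $u$, $v$ are smooth on $[-1,1]$, and that $a_i/s_i$, $(1-t^2)G$, $(1-t^2)H$ are positive there.

{\rm (a)} The tensor $g$ extends to a smooth metric on $M$. If $u=v=0$ and $a_i=A_is_i$ with constants $A_i>0$, then $g$ is isometric to $2A_2\,g_\kappa$, where $\kappa=A_1/A_2$.

{\rm (b)} The set of values of the sectional curvature of $g$ does not depend on $p_1,p_2$.

{\rm (c)} Let $(A_1,A_2)$ range in a compact subset of $(0,\infty)^2$. There are $c,C>0$, independent of $p_1,p_2$, such that if
\[
\rho=\sum_i\|a_i/s_i-A_i\|_{C^2}+\|u\|_{C^2}+\|v\|_{C^2}\le c,
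\]
then the extreme sectional curvatures of $g$ differ from those of $2A_2\,g_\kappa$ by at most $C\rho$.
\end{lemma}

\begin{proof}
On the unit sphere $s_i=2|z_i|^2$, so that
\[
\sum_i\frac{2a_i}{s_i}|dz_i|^2=\sum_i\Big(\frac{a_i}{4s_i^2}\,dt^2+a_i\gamma_i+a_i|\theta_i|^2\Big).
\]
This is a smooth metric on the sphere. Its quotient $\hat g$ is the metric (\ref{metric}) with $u=v=0$, and it is the quotient of an ellipsoid when the $a_i/s_i$ are constant. In general, writing $\hat H=H-u$,
\begin{equation}\label{smooth}
g=\hat g+\frac v4\,dt^2-\frac{u}{H\hat H}\,\gamma_0 .
\end{equation}
The form
\[
(1-t^2)(\theta_1-\theta_2)=4|z_2|^2\,\mathrm{Im}(z_1^*dz_1)-4|z_1|^2\,\mathrm{Im}(z_2^*dz_2)
\]
is smooth on the sphere and vanishes where $|t|=1$. Hence $g-\hat g$ is smooth on $M$ and vanishes there too. This proves (a).

A point of $M$ and a tangent plane at that point are represented by three vectors of $\K^{p_1}\oplus\K^{p_2}$. After applying an element of $U(p_1,\K)\times U(p_2,\K)$, we may assume that they lie in $\K^3\oplus\K^3$. The corresponding $\K P^5$ is totally geodesic, because it is a component of the fixed point set of the isometry that changes the sign of all the other coordinates. Its induced metric is (\ref{metric}) with $p_1=p_2=3$ and the same functions. This proves (b). It also reduces (c) to the fixed manifold $\K P^5$, where the claim follows from (\ref{smooth}).
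\end{proof}

We now choose the potential. Let $\tau\in(-1,1)$ be a parameter, and put
\begin{equation}\label{param}
\lambda=kN,\quad \eps=\frac2\lambda,\quad x=t-\tau,\quad q_i=\frac{p_i}{N},\quad \sigma=q_1-q_2,\quad A_i=\frac{q_i}{s_i(\tau)} .
\end{equation}
Thus $q_1=(1+\sigma)/2$, $q_2=(1-\sigma)/2$ and $\eps m_i/2=q_i-\eps k/2$. We look for $a_i$ in the form
\begin{equation}\label{ai}
a_i=A_is_i+y_i,\qquad y_i(e_i)=y_i'(e_i)=0 .
\end{equation}

We have $|\nabla t|^2=4\Psi$. The eigenvalues of $\Hess(t)$ on the four summands of (\ref{metric}) are
\begin{equation}\label{hess}
2\Psi',\qquad -2\Psi H'/H,\qquad 2\Psi a_1'/a_1,\qquad 2\Psi a_2'/a_2,
\end{equation}
with multiplicities $1,d,m_1,m_2$. Define $f=f(t)$, up to a constant, by
\begin{equation}\label{potential}
\eps f'=xG+\sum_i\Big(q_i-\frac{\eps k}{2}\Big)\frac{a_i'}{a_i}-\frac\eps2\Big(\frac{G'}{G}+d\,\frac{H'}{H}\Big).
\end{equation}
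The residue of the right-hand side at $e_i$ is $-q_i+q_i-\frac{\eps k}2+\frac\eps2(1+d)=0$. Hence $f$ is smooth on $M$. By (\ref{hess}), equation (\ref{potential}) says precisely that
\begin{equation}\label{eigen}
\Delta_fx=-2\lambda x .
\end{equation}
Therefore, on functions of $t$,
\[
\frac1{2\lambda}\Delta_f=\LL:=\eps\Psi\frac{d^2}{dt^2}-x\frac{d}{dt}.
\]

Let $E=Ric+\Hess(f)-\lambda g$. This tensor is invariant under $U(p_1,\K)\times U(p_2,\K)$ and, if $\K=\C$, under complex conjugation. It follows that $E$ is diagonal with respect to the four summands of (\ref{metric}) and is a multiple of $g$ on each of them. We call its eigenvalues $E_t,E_0,E_1,E_2$. To compute them, we introduce
\begin{align*}
J_i&=\frac{\Psi a_i'^2}{a_i}-1-d\Big(\frac1{Ha_i}-1\Big),\qquad
I_i=q_i\Big(\frac{a_i'^2}{a_i^2}+\frac1{s_i^2}-\frac{2a_i}{A_is_i^3}\Big),\\
J_3&=\frac{d-1}2H^2-\frac{\Psi H'^2}{H}+\sum_i\Big(\frac{\Psi a_i'^2}{a_i^3}-\frac{3d-1}{2a_i^2}+\frac{d}{Ha_i^3}\Big),\\
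J_4&=\frac d2\frac{H'^2}{H^2}-\frac32\frac{G'^2}{G^2}+\sum_i\Big(\frac{J_i}{s_i^2}+\frac{6\Psi a_i}{s_i^4}-\frac{4\Psi a_i's_i'}{s_i^3}-\frac k2\frac{a_i'^2}{a_i^2}\Big).
\end{align*}
These expressions involve only first derivatives and do not contain $\eps$. We check in the Appendix that they have no poles at $t=\pm1$, and that $J_i(e_i)=0$. Note also that $I_i=0$ when $y_i=0$.

\begin{lemma}\label{lem_eq}
With the above notation,
\begin{align}
-\frac\eps2a_iE_i&=(\LL+1)y_i-\eps J_i,\label{eq1}\\
\frac\eps2\Big(HE_0-\sum_i\frac{E_i}{a_i}\Big)&=(\LL-1)u+\eps J_3,\label{eq2}\\
-\frac\eps2\Big(GE_t-\sum_i\frac{a_iE_i}{s_i^2}\Big)&=(\LL-1)v+I_1+I_2+\eps J_4.\label{eq3}
\end{align}
\end{lemma}

\begin{proof}
A regular level set of $t$ fibres over $\K P^{p_1-1}\times\K P^{p_2-1}$, with totally geodesic round $d$-spheres as fibres. Over each factor its O'Neill tensor is that of the Hopf fibration, and $\gamma_i$ has Ricci curvature $m_i+3d-1$. O'Neill's formulas, \cite[Chapter 9]{B}, and the equations of Gauss and Riccati give
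\begin{align*}
E_i&=-\tfrac12\Delta_f\log a_i+\frac{m_i+3d-1}{a_i}-\frac{2d}{Ha_i^2}-\lambda,\\
E_0&=\tfrac12\Delta_f\log H+(d-1)H+\frac1H\sum_i\frac{m_i}{a_i^2}-\lambda .
\end{align*}
For the radial component we apply to $x$ the weighted Bochner identity
\[
\tfrac12\Delta_f|\nabla x|^2=|\Hess(x)|^2+\langle\nabla x,\nabla\Delta_fx\rangle+(\lambda+E_t)|\nabla x|^2 .
\]
By (\ref{hess}) and (\ref{eigen}) it yields
\[
E_t=\frac{\Delta_f\Psi}{2\Psi}-\frac{\Psi'^2}{\Psi}-\Psi\Big(\sum_im_i\frac{a_i'^2}{a_i^2}+d\,\frac{H'^2}{H^2}\Big)+\lambda .
\]
These three formulas can be rewritten as
\begin{align*}
-\frac\eps2a_iE_i&=(\LL+1)a_i-q_i-\eps J_i,\\
\frac\eps2\frac{E_i}{a_i}&=(\LL-1)\frac1{a_i}+\frac{\eps m_i}{2a_i^2}-\eps\Big(\frac{\Psi a_i'^2}{a_i^3}-\frac{3d-1}{2a_i^2}+\frac d{Ha_i^3}\Big),\\
\frac\eps2HE_0&=(\LL-1)H+\sum_i\frac{\eps m_i}{2a_i^2}+\eps\Big(\frac{d-1}2H^2-\frac{\Psi H'^2}{H}\Big),\\
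-\frac\eps2GE_t&=(\LL-1)G+\sum_i\Big(q_i-\frac{\eps k}2\Big)\frac{a_i'^2}{a_i^2}+\eps\Big(\frac d2\frac{H'^2}{H^2}-\frac32\frac{G'^2}{G^2}\Big),
\end{align*}
where the first two lines are two forms of the formula for $E_i$. Since $(\LL+1)(A_is_i)=q_i$, the first line is (\ref{eq1}). Subtracting the second line, summed over $i$, from the third gives (\ref{eq2}). Finally, using $xs_i'=s_i-q_i/A_i$, we find
\[
(\LL-1)\frac{a_i}{s_i^2}=\frac{(\LL+1)a_i}{s_i^2}-\frac{2q_ia_i}{A_is_i^3}+\eps\Psi\Big(\frac{6a_i}{s_i^4}-\frac{4a_i's_i'}{s_i^3}\Big).
\]
Inserting this and the first line in the fourth gives (\ref{eq3}).
\end{proof}

We shall first solve the soliton equation up to two constants. The Bianchi identity shows that these constants are not independent.

\begin{lemma}\label{lem_bianchi}
Suppose that $E_t=E_0=0$ and $a_iE_i=2\mu_is_i^2$, with constants $\mu_1,\mu_2$. If $\mu_1+\mu_2=0$, then $E=0$.
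\end{lemma}

\begin{proof}
The contracted Bianchi identity gives
\[
e^f\operatorname{div}(e^{-f}E)=\tfrac12\,d\big(\operatorname{tr}E+\Delta_ff+2\lambda f\big).
\]
Evaluate it on $\nabla x$ and integrate against $e^{-f}d\mathrm{vol}$. The term $\Delta_ff+2\lambda f$ does not contribute, because of (\ref{eigen}) and the symmetry of $\Delta_f$. By (\ref{hess}) we obtain
\begin{align*}
0&=\int_M\Big(\langle E,\Hess(x)\rangle+\tfrac12\langle\nabla\operatorname{tr}E,\nabla x\rangle\Big)e^{-f}d\mathrm{vol}\\
&=\sum_i2m_i\int_M\frac{\Psi\,(a_iE_i)'}{a_i}\,e^{-f}d\mathrm{vol}.
\end{align*}
Since $(a_iE_i)'=4\mu_is_is_i'$ and $s_1'=-s_2'$, this reads $c_1\mu_1=c_2\mu_2$ with $c_1,c_2>0$. Hence $\mu_1+\mu_2=0$ forces $\mu_1=\mu_2=0$.
\end{proof}

\section{Estimates for the weighted Laplacian in the complex domain}

In this section and in the next one, $\eps>0$, $\tau$ and $\sigma$ are independent parameters, and $q_i$, $A_i$ are the functions of $(\tau,\sigma)$ given above. We fix $\eta\in(0,1/2)$ and set $Q=[-1+\eta,1-\eta]^2$. Constants denoted by $C$ and those implicit in $O(\cdot)$ depend only on $\eta$, and $\eps$ is assumed to be small in terms of $\eta$.

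Let $D=\{t\in\C:|t|<R\}$, with $R>1$ to be chosen. We denote by $\A_j$ the Banach space of holomorphic functions on $D$ whose derivatives up to order $j$ extend continuously to $\overline D$. Its norm is $\|y\|_j=\sum_{l\le j}\max|y^{(l)}|$. The unknowns $Y=(y_1,y_2,u,v)$ range in
\[
\mathcal X=\{Y\in\A_1^4:\ y_i(e_i)=y_i'(e_i)=0\},
\]
and they determine $a_i,G,H,\Psi$ through (\ref{GH}) and (\ref{ai}).

Suppose for a moment that $Y=0$ and $(\tau,\sigma)\in Q$. Put $c=(A_1-A_2)/(A_1+A_2)\in(-1,1)$. Then
\[
(1-t^2)G=(A_1+A_2)(1-ct),\qquad (1-t^2)H=\frac{A_1+A_2}{A_1A_2}(1+ct),
\]
and
\[
\omega:=-\frac{\Psi}{tx}=\frac{1-t^{-2}}{(A_1+A_2)(1-ct)(1-\tau/t)} .
\]
On the unit circle,
\[
\mathrm{Re}\,\big[(1-ct)(1-\tau/t)\big]=1+c\tau-(c+\tau)\mathrm{Re}\,t\ge\min_\pm\,(1\pm c)(1\pm\tau)>0 .
\]
We fix $R>1$ so close to $1$ that, for all $(\tau,\sigma)\in Q$, we have $|c|R<1$ and this real part is still positive on $\partial D$. The numerator of $\omega$ also has positive real part on $\partial D$. Hence the values of $\omega$ on $\partial D$ lie in a compact subset of $\C\setminus(-\infty,0]$.

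By the maximum principle, division by $s_i$ is bounded on the functions in $\A_1$ that vanish at $e_i$. We can therefore choose $\delta>0$, depending only on $\eta$, with the following property. If $(\tau,\sigma)$ lies in the $\delta$-neighbourhood $\mathcal U$ of $Q$ in $\C^2$ and $\|Y\|<\delta$, then:
\begin{itemize}
\item[(A)] $|\tau|\le1-\eta/2$ and $\mathrm{Re}\,q_i>0$;
\item[(B)] the functions $a_i/s_i$, $(1-t^2)G$, $(1-t^2)H$ and their reciprocals have norm at most $C$ in $\A_1$;
\item[(C)] $|1+r\omega|\ge1/C$ on $\partial D$, for every $r\ge0$.
\end{itemize}
In the rest of this section, $(Y,\tau,\sigma)$ is any such triple.

\begin{lemma}\label{lem_first}
The operator $\mathcal Dw=\eps\Psi w'-xw$, from $\A_1$ to $\A_0$, satisfies
\[
\|w\|_0\le C\|\mathcal Dw\|_0,
\]
and it is Fredholm of index at least $-1$.
\end{lemma}

\begin{proof}
Let $w\not\equiv0$, and let $t\in\partial D$ be a point where $|w|$ attains its maximum. There the tangential derivative of $|w|^2$ vanishes and the radial one is non-negative. Thus $j=tw'/w$ is real and non-negative. At that point
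\[
\mathcal Dw=-xw\,(1+\eps j\omega),
\]
and the estimate follows from (A) and (C).

The function $-xG/\eps$ has simple poles at $e_1,e_2$, with residues $q_1/\eps,q_2/\eps$, and no other pole in $\overline D$. It is therefore the logarithmic derivative of
\[
\varrho=s_1^{q_1/\eps}s_2^{q_2/\eps}e^{b},
\]
with $b$ holomorphic on $D$. The equation $\mathcal Dw=F$ reads $\eps(\varrho w)'=\varrho GF$. Since $\mathrm{Re}\,q_i>0$, termwise integration shows that
\[
w_i=\frac1{\eps\varrho}\int_{e_i}^t\varrho GF
\]
is a solution which is holomorphic near $e_i$. If $\int_{-1}^1\varrho GF=0$, then $w_1=w_2$ on $(-1,1)$, and we get a holomorphic solution near $[-1,1]$. The equation has no other singular point in $\overline D$, and every loop in $D\setminus\{\pm1\}$ can be deformed into a neighbourhood of $[-1,1]$. Hence this solution continues to an element of $\A_1$. So the range of the injective operator $\mathcal D$ contains a closed subspace of codimension at most one.
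\end{proof}

\begin{lemma}\label{lem_second}
Let $F\in\A_0$.

{\rm (a)} The equation $(\LL-1)y=F$ has a unique solution $y\in\A_2$, and $\|y\|_1\le C\|F\|_0$.

{\rm (b)} For each $i$ there is a unique pair $(y,\mu)\in\A_2\times\C$ such that
\[
(\LL+1)y+\mu s_i^2=F,\qquad y(e_i)=0 .
\]
It satisfies $\|y\|_1+|\mu|\le C\|F\|_0$ and
\begin{equation}\label{mu}
\big|2\mu\,s_i(\tau)s_i'-F'(\tau)\big|\le C\eps\|F\|_0 .
\end{equation}
If $F(e_i)=0$, then $y'(e_i)=0$.
\end{lemma}

\begin{proof}
We have $\LL=\mathcal D\circ\frac d{dt}$. The operator $\frac d{dt}:\A_2\to\A_1$ has index $1$, and the inclusion $\A_2\subset\A_0$ is compact. Thus $\LL\pm1:\A_2\to\A_0$ is Fredholm of non-negative index. So is the operator in (b), where one condition and one unknown have been added. It is therefore enough to prove the estimates, which imply injectivity.

(a) From $\mathcal Dy'=F+y$ we get $\|y'\|_0\le C(\|F\|_0+\|y\|_0)$. The equation can also be written as
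\[
(xy)'=\eps(\Psi y')'-\eps\Psi'y'-F .
\]
Integrating from $\tau$ to a point of $\partial D$ and using (B), we obtain $\|y\|_0\le C\|F\|_0+C\eps\|y'\|_0$. The two inequalities give the claim for small $\eps$.

(b) The function $W=y-xy'$ satisfies $W'=-xy''$, whence
\[
\mathcal DW=-x(F-\mu s_i^2).
\]
Thus $\|W\|_0\le C(\|F\|_0+|\mu|)$. Integrate $(y/x)'=-W/x^2$ from $e_i$, first radially to $\partial D$ and then along $\partial D$. This bounds $y$ on $\partial D$, and then also $y'=(y-W)/x$. So
\[
\|y\|_1\le C(\|F\|_0+|\mu|).
\]
Differentiating the equation at $t=\tau$ gives
\[
2\mu\,s_i(\tau)s_i'-F'(\tau)=-\eps(\Psi y'')'(\tau).
\]
By Cauchy's estimates, the right-hand side is at most $C\eps(\|F\|_0+|\mu|)$ in modulus. For small $\eps$ we deduce first that $|\mu|\le C\|F\|_0$, and then the remaining estimates. The last assertion follows by evaluating the equation at $e_i$, where $\Psi=0$ and $x\ne0$.
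\end{proof}

\section{Existence of solitons up to two constants}

By Lemma \ref{lem_eq}, the conditions $E_t=E_0=0$ and $a_iE_i=2\mu_is_i^2$ are equivalent to the system
\begin{equation}\label{system}
\left\{
\begin{aligned}
(\LL+1)y_i&=\eps\big(J_i-\mu_is_i^2\big),\\
(\LL-1)u&=-\eps\Big(J_3+\sum_i\mu_i\frac{s_i^2}{a_i^2}\Big),\\
(\LL-1)v&=-I_1-I_2-\eps\big(J_4-\mu_1-\mu_2\big).
\end{aligned}
\right.
\end{equation}

\begin{theorem}\label{th_system}
For small $\eps$ and for every $(\tau,\sigma)\in\mathcal U$, the system (\ref{system}) has a unique solution $(Y,\mu_1,\mu_2)$ with $Y\in\mathcal X\cap\A_2^4$ and $\|Y\|<\delta$. It depends holomorphically on $(\tau,\sigma)$, and it is real on $[-1,1]$ when the parameters are real. Moreover, uniformly on $\mathcal U$,
\begin{gather}
\|Y\|\le C\eps,\qquad \eps f'=\frac{\sigma-\tau}{1-\tau^2}+O(\eps)\quad\text{in }\A_0,\label{small}\\
\mu_1+\mu_2=\frac{2A_1A_2}{1-\tau^2}\Big(d-\frac1{\phi^2}\Big)+O(\eps),\label{melnikov}
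\end{gather}
where $f'$ is defined by (\ref{potential}) and
\begin{equation}\label{phi}
\phi=q_2\frac{A_1}{A_2}+q_1\frac{A_2}{A_1}=1+\frac{2\tau(\tau-\sigma)}{1-\tau^2}.
\end{equation}
\end{theorem}

\begin{proof}
By (B) and the Appendix, the functions $J_1,\dots,J_4,I_1,I_2$ belong to $\A_0$. On $\partial D$ they are rational expressions in $Y$, $Y'$ and the parameters, with denominators bounded away from zero. Hence they define bounded holomorphic maps from $\{\|Y\|<\delta\}\times\mathcal U$ to $\A_0$, and $\|I_i\|_0\le C\|y_i\|_1$.

Given $Y$, we form $\LL$, $J_1,\dots,J_4$ and $a_i$ from $Y$, and define $\Phi(Y)=(\tilde y_1,\tilde y_2,\tilde u,\tilde v)$ in two steps. First, Lemma \ref{lem_second}(b) provides $\tilde y_i$ and $\tilde\mu_i$ with
\[
(\LL+1)\tilde y_i+\eps\tilde\mu_is_i^2=\eps J_i,\qquad \|\tilde y_i\|_1\le C\eps,\qquad|\tilde\mu_i|\le C .
\]
Since $J_i(e_i)=0$, we have $\tilde y_i(e_i)=\tilde y_i'(e_i)=0$. Next, Lemma \ref{lem_second}(a) provides solutions $\tilde u,\tilde v$ of the last two equations of (\ref{system}), where $\mu_i$ is replaced by $\tilde\mu_i$ and $I_i$ is computed from $\tilde y_i$. Both right-hand sides are $O(\eps)$ in $\A_0$. We conclude that
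\[
\Phi(Y)\in\mathcal X,\qquad\|\Phi(Y)\|\le C\eps .
\]

The operators inverted here are isomorphisms between fixed Banach spaces, and they depend holomorphically on $(Y,\tau,\sigma)$. So $\Phi$ is holomorphic in these variables. By Cauchy's estimate, its differential in $Y$ has norm at most $C\eps$ on the ball $\|Y\|\le\delta/2$. For small $\eps$, the map $\Phi$ is thus a contraction of that ball, and it has no fixed point outside it. Its fixed points are exactly the solutions of (\ref{system}). The solution is a uniform limit of iterates, so it is holomorphic in $(\tau,\sigma)$. Reality follows from uniqueness, by conjugation.

When $Y=0$ we have
\[
xG+\sum_iq_i\frac{a_i'}{a_i}=A_1-A_2=\frac{\sigma-\tau}{1-\tau^2}.
\]
Together with $\|Y\|\le C\eps$, this proves the estimate for $\eps f'$ on $\partial D$, and hence on $D$.

It remains to compute the constants. By (\ref{mu}), and since $\|Y\|\le C\eps$,
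\[
2\mu_is_i(\tau)s_i'=J_i'(\tau)\big|_{Y=0}+O(\eps).
\]
For $Y=0$,
\[
J_1=\frac{A_1s_2}{A_1s_2+A_2s_1}-\frac{d\,A_2s_2}{A_1s_1+A_2s_2}+d-1,\qquad J_1+J_2=d-1 .
\]
At $t=\tau$ the two denominators are equal to $\phi$ and to $1$. Therefore
\[
J_1'(\tau)=-J_2'(\tau)=2A_1A_2(d-\phi^{-2}),
\]
and (\ref{melnikov}) follows.
\end{proof}

\section{Non-triviality and curvature estimates}

We write $\mathcal M(\tau,\sigma)=\mu_1+\mu_2$, and we denote by $\mathcal M_0$ the leading term in (\ref{melnikov}). The remainder $\mathcal R=\mathcal M-\mathcal M_0$ is holomorphic and $O(\eps)$ on $\mathcal U$. Hence its first and second derivatives are $O(\eps)$ on $Q$.

\begin{proof}[Proof of Theorem \ref{th_family}]
Choose $\eps$ and $\sigma$ as in (\ref{param}), so that $|\sigma|\le1-2\eta$, and take $N$ large. For real $\tau$, the solution given by Theorem \ref{th_system} satisfies the hypotheses of Lemma \ref{lem_metric}. It thus defines a smooth invariant metric $g$ and a smooth function $f$ on $\K P^{N-1}$. By Lemma \ref{lem_bianchi}, they solve (\ref{soliton}) whenever $\mathcal M(\tau,\sigma)=0$.

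The map $\tau\mapsto A_1/A_2=\frac{q_1(1-\tau)}{q_2(1+\tau)}$ is a diffeomorphism of $(-1,1)$ onto $(0,\infty)$. Let $\tau_0$ be the point that corresponds to $\kappa$. By (\ref{phi}), equation (\ref{balance}) says that $\phi=1/\sqrt d$ at $\tau_0$. We claim that $\mathcal M(\cdot,\sigma)$ has a zero $\tau=\tau_0+O(\eps)$ at which $f'$ vanishes nowhere.

\medskip
\textit{The case $\K=\HH$.} From
\[
\phi=q_1\frac{1-\tau}{1+\tau}+q_2\frac{1+\tau}{1-\tau}
\]
and $\phi(\tau_0)<1$ we get $|\tau_0|<(1-\eta)/(1+\eta)$. So $\tau_0$ stays away from the ends of $[-1+\eta,1-\eta]$. The discriminant of $q_2\kappa^2-\kappa/\sqrt3+q_1$ is at least $\eta/3$. Hence $\tau_0$ is a simple zero of $\mathcal M_0(\cdot,\sigma)$, and by compactness $|\partial_\tau\mathcal M_0|\ge1/C$ there. The intermediate value theorem gives a zero $\tau=\tau_0+O(\eps)$ of $\mathcal M(\cdot,\sigma)$. By (\ref{phi}),
\[
2\tau_0(\sigma-\tau_0)=(1-1/\sqrt3)(1-\tau_0^2),
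\]
so that $|\sigma-\tau|\ge1/C$. Then (\ref{small}) shows that $f'$ has no zero.

\medskip
\textit{The case $\K=\C$.} Here $\tau_0=0$ and, by (\ref{phi}),
\[
\mathcal M_0=\tau(\tau-\sigma)\,\Omega,\qquad\Omega=\frac{4A_1A_2(\phi+1)}{(1-\tau^2)^2\phi^2}\ge\frac1C\quad\text{on }Q .
\]
The zero $\tau=\sigma$ corresponds to the Fubini--Study metric. Since $\sigma$ can be as small as $1/N$, we have to separate the two zeros with care. We use two exact properties of (\ref{system}), which hold for all $(\tau,\sigma)\in Q$.

First, if $\tau=\sigma$, then $A_1=A_2=1/2$, and $Y=0$ gives
\[
a_i=\frac{s_i}2,\qquad G=\frac1{1-t^2},\qquad H=\frac4{1-t^2}.
\]
Substitution, with $d=1$, shows that $J_1=J_2=J_3=J_4=0$ and $f'=0$. By uniqueness, this is the solution of Theorem \ref{th_system}, with $\mu_1=\mu_2=0$. Consequently, both $\mathcal R$ and the remainder in the second formula of (\ref{small}) vanish on the diagonal $\tau=\sigma$. The latter remainder is also holomorphic and $O(\eps)$ on $\mathcal U$. Therefore
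\begin{equation}\label{fprime}
\eps f'=(\sigma-\tau)\Big(\frac1{1-\tau^2}+O(\eps)\Big)\quad\text{in }\A_0,\qquad(\tau,\sigma)\in Q .
\end{equation}

Second, replacing $t$ by $-t$ and exchanging the indices $1$ and $2$ transforms the system with parameters $(\tau,\sigma)$ into the one with parameters $(-\tau,-\sigma)$. By uniqueness, $\mathcal M$ is an even function of $(\tau,\sigma)$, and so is $\mathcal R$. Hence $\partial_\tau\mathcal R(0,0)=0$, and $|\partial_\tau\mathcal R|\le C\eps(|\tau|+|\sigma|)$ on $Q$. Integrating from the diagonal, we obtain
\[
\mathcal M=(\tau-\sigma)\big(\tau\Omega+\mathcal R_1\big),\qquad|\mathcal R_1|\le C\eps(|\tau|+|\sigma|),
\]
with $\mathcal R_1$ continuous.

Now $\sigma\ne0$, because $p_1\ne p_2$. For a suitable constant $C'$ and small $\eps$, the second factor has opposite signs at $\tau=\pm C'\eps|\sigma|$. It thus has a zero with $|\tau|\le C'\eps|\sigma|<|\sigma|$. By (\ref{fprime}), $f'$ vanishes nowhere, and the claim is proved.

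\medskip
In both cases we have obtained a non-trivial soliton. By (\ref{small}) and Cauchy's estimates, the functions $a_i/s_i-A_i(\tau_0)$, $u$ and $v$ are $O(1/N)$ in $C^2[-1,1]$. Lemma \ref{lem_metric}(c) then compares the extreme sectional curvatures of $g/(2A_2(\tau_0))$ with those of $g_\kappa$, with an error at most $C/N$. Finally, $\kappa$ ranges in a compact subset of $(0,\infty)$. By Lemma \ref{lem_metric}(b), the sectional curvature of $g_\kappa$ has a positive lower bound that depends only on $\eta$. So $g$ is positively curved for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
Apply Theorem \ref{th_family} with $\K=\C$, $\eta=1/3$ and $p_1-p_2\in\{1,2\}$, according to the parity of $N=n+1$. Then $\kappa=1+O(1/n)$. By Lemma \ref{lem_metric}(c), the extreme sectional curvatures of $g_\kappa$ are $1+O(1/n)$ and $4+O(1/n)$.
\end{proof}

\begin{remark}
For these solitons, (\ref{fprime}) gives $f'=p_1-p_2+O(1/n)$ in $\A_0$. By (\ref{hess}), the eigenvalues of $\Hess(f)$ are bounded independently of $n$, while $\lambda=2n+2$. Hence
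\[
\Big(1-\frac Cn\Big)\lambda g\le Ric\le\Big(1+\frac Cn\Big)\lambda g .
\]
Thus the equality $\inf S=m\lambda$, which implies triviality by \cite{PRS}, cannot be relaxed to $\inf S\ge(1-c)m\lambda$ with $c>0$ independent of the dimension, even for almost $1/4$-pinched solitons.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor_sharp}]
(a) For $\delta<1/4$, rescale the solitons of Theorem \ref{th_main}. Let $\delta\ge1/4$. The soliton is compact by Myers' theorem, and by \cite{H}, \cite{I} we may assume $m\ge4$. According to \cite{BS2}, a compact manifold with positive, weakly $1/4$-pinched sectional curvature either is locally symmetric, or converges under the normalized Ricci flow to a metric of constant curvature. A soliton evolves by scalings and diffeomorphisms, so in the second case it already has constant curvature. In both cases $S$ is constant, and the soliton is trivial.

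(b) Take the product of a soliton from Theorem \ref{th_main} with $\R^l$, $l\ge1$, and add $\frac\lambda2|y|^2$ to the potential. The sectional curvature is non-negative. The scalar curvature is not constant, so the product is not rigid.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_count}]
On a compact soliton, the metric determines $\lambda$, and it determines $f$ up to an additive constant. Since $f'$ has no zero, the critical set of $f$ is the disjoint union of $\K P^{p_1-1}$ and $\K P^{p_2-1}$. So the homothety class determines the unordered pair $\{p_1,p_2\}$.

For $\K=\C$ we count the pairs with $\eta N\le p_1<p_2$, and let $\eta\to0$. For $\K=\HH$ and $p_1<p_2$, the condition $12p_1p_2<N^2$ means that $q_1<\frac12(1-\sqrt{2/3})$, and each admissible pair gives two solitons. With the normalization $\lambda=kN$, the metric induced on the critical component $\K P^{p_2-1}$ is $a_2(-1)\gamma_2$, where
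\[
a_2(-1)=\frac{2q_2}{1-\tau_0}+O(\eps).
\]
The two values of $\tau_0$ differ by at least $1/C$, so these two solitons are not homothetic for large $N$. Letting $\eta\to0$ gives the stated number. The last assertion follows from the second example of the Introduction.
\end{proof}

\section*{Appendix}

We verify that $J_1,\dots,J_4,I_1,I_2$ have no poles at $t=\pm1$, and that $J_i(e_i)=0$. By symmetry it is enough to consider $t=-1$. Write $s=s_1$, $a=a_1$ and $A=A_1$, and let $\equiv$ denote equality modulo $O(s^2)$. By (\ref{GH}) and (\ref{ai}), there are constants $\alpha,\beta,\chi$ such that
\[
\frac{a}{As}\equiv1+\alpha s,\qquad\frac{sG}{A}\equiv1+\beta s,\qquad AsH\equiv1+\chi s .
\]
The functions $\Psi$ and $1/H$ are regular at $t=-1$. Hence so are $J_2$, $I_2$ and the terms with $i=2$ in $J_3$ and $J_4$. For the other terms we have
\begin{gather*}
\frac{s^2a'^2}{a^2}\equiv1+2\alpha s,\qquad\frac{s^2G'^2}{G^2}\equiv1-2\beta s,\qquad\frac{s^2H'^2}{H^2}\equiv1-2\chi s,\\
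\frac{\Psi a}{s^2}\equiv1+(\alpha-\beta)s,\qquad\frac{\Psi a'}{s}\equiv1+(2\alpha-\beta)s,\\
\frac{\Psi a'^2}{a}\equiv1+(3\alpha-\beta)s,\qquad\frac1{Ha}\equiv1-(\alpha+\chi)s .
\end{gather*}
It follows that
\[
J_1\equiv\big((3+d)\alpha-\beta+d\chi\big)s,
\]
so that $J_1(-1)=0$, and that
\[
s^2I_1/q_1\equiv(1+2\alpha s)+1-2(1+\alpha s)=0 .
\]
Taking the terms in the order in which they appear in the definitions,
\begin{align*}
A^2s^2J_3\equiv{}&\frac{d-1}2(1+2\chi s)-\big(1-(\beta+\chi)s\big)+\big(1+(\alpha-\beta)s\big)\\
&-\frac{3d-1}2(1-2\alpha s)+d\big(1-(3\alpha+\chi)s\big)=0,
\end{align*}
and, since $k=d+1$,
\begin{align*}
s^2J_4\equiv{}&\frac d2(1-2\chi s)-\frac32(1-2\beta s)+\big((3+d)\alpha-\beta+d\chi\big)s\\
&+6\big(1+(\alpha-\beta)s\big)-4\big(1+(2\alpha-\beta)s\big)-\frac{d+1}2(1+2\alpha s)=0 .
\end{align*}
Thus $I_1$, $J_3$ and $J_4$ are regular at $t=-1$. The computation is equally valid for complex values of the parameters and of the unknowns.

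\end{document}
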